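\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\bs}{\boldsymbol}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}

\title{Signs, rates and existence of radial pure multi-bubbles for the energy-critical wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

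\begin{document}
\begin{abstract}
We study radial solutions of the focusing energy-critical wave equation in dimension $N\ge6$ which approach a sum of $n$ decoupled ground states, with no radiation. For every $n$ we prove that all the bubbles have the same sign, that their scales obey a universal law, and that such solutions exist. The proofs rest on a smoothing estimate, local in time, for solutions without outgoing radiation.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting of the problem and the main results}
We consider radial solutions of
\begin{equation}\label{nlw}
\partial_t^2u=\Delta u+f(u),\qquad f(u)=|u|^{\frac4{N-2}}u,\qquad x\in\mathbb R^N,
\end{equation}
and write $\bs u=(u,u_t)$. The Cauchy problem is locally well posed in $\cE=\dot H^1\times L^2$ (see \cite{BCLPZ} for $N\ge 6$). It conserves the energy $E(\bs u)=\int\frac12u_t^2+\frac12|\nabla u|^2-\frac{N-2}{2N}|u|^{\frac{2N}{N-2}}$. The nonzero radial stationary solutions are $\pm\bs W_\lam=(\pm W_\lam,0)$, where
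\[
W(x)=\Big(1+\frac{|x|^2}{N(N-2)}\Big)^{-k},\qquad W_\lam(x)=\lam^{-k}W(x/\lam),\qquad k:=\frac{N-2}2 .
\]

A radial solution which is bounded in $\cE$ resolves into decoupled bubbles $\pm\bs W_{\lam_j(t)}$ and a radiation term. This was proved in \cite{DKM1,DKM2} for odd $N$, in \cite{DKMM,CDKM} for $N=4,6$, and in \cite{JL} for all $N\ge4$. These theorems do not say which configurations occur. We answer this question when the radiation vanishes. A radial solution $\bs u:[t_0,T_+)\to\cE$ is a \emph{pure $n$-bubble} with signs $\iota_j\in\{\pm1\}$ if, as $t\to T_+$,
\begin{equation}\label{pure}
\Big\|\bs u(t)-\sum_{j=1}^n\iota_j\bs W_{\lam_j(t)}\Big\|_\cE\to0,\qquad \lam_1(t)\ll\dots\ll\lam_n(t)\ll\tau(t).
\end{equation}
Here $\tau(t)=t$ if $T_+=\infty$, and $\tau(t)=T_+-t$ otherwise.

Jendrej \cite{J1} excluded pure two-bubbles with opposite signs for all $N\ge3$. In \cite{J2} he constructed a pure two-bubble with equal signs for $N=6$. In low dimensions there is no pure $n$-bubble with $n\ge2$: this is due to Shen \cite{Sh} for $N=3$, where radiation is also allowed, and to Zhang \cite{Z} for $N=4,5$. For $N\ge6$ and $n\ge3$, neither the possible signs nor the existence seem to have been known. Set
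\[
\Lambda=k+r\partial_r,\qquad \kappa=\int(\Lambda W)^2,\qquad \omega=\Big(\frac k\kappa\int f(W)\Big)^{1/2}.
\]
For $N=6$ one finds $\omega=\sqrt{5/4}$.

\begin{mainthm}\label{thm1}
Let $N\ge6$ and let $\bs u$ be a pure $n$-bubble. Then
\[
\iota_1=\dots=\iota_n,\qquad T_+=\infty,\qquad \lam_n(t)\to\lam_\infty\in(0,\infty).
\]
The other scales behave as follows when $t\to\infty$.
\begin{itemize}
\item If $N\ge7$, then $\lam_j(t)=(c_j+o(1))\,\lam_\infty\,(t/\lam_\infty)^{-\alpha_j}$, where
\[
\alpha_j=\Big(\frac{N-2}{N-6}\Big)^{n-j}-1,\qquad c_n=1,\qquad c_j^{k-2}=\omega^{-2}\alpha_j(\alpha_j+1)\,c_{j+1}^k\quad(j<n).
\]
\item If $N=6$, then
\[
\log\frac{\lam_n}{\lam_{n-1}}=(1+o(1))\frac{\omega t}{\lam_\infty},\qquad
\log\frac{\lam_{j+1}}{\lam_j}=(1+o(1))\frac{\lam_{j+2}}{\lam_{j+1}}\quad(j\le n-2).
\]
\end{itemize}
\end{mainthm}

\begin{mainthm}\label{thm2}
For every $N\ge6$ and every $n\ge1$ there exists a pure $n$-bubble.
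\end{mainthm}

Together with the results of \cite{Sh,Z} quoted above, this settles the question in all dimensions.

\begin{corollary}
Let $N\ge3$ and $n\ge2$. A pure $n$-bubble with signs $(\iota_j)$ exists if and only if $N\ge6$ and $\iota_1=\dots=\iota_n$.
\end{corollary}

\begin{remark}
That $T_+=\infty$ and that $\lam_n$ converges can also be obtained from the arguments of \cite{JL}, see \cite[Remark 1.6]{Z}. The new content is the signs, the rates and the existence. We do not parametrize the set of pure $n$-bubbles, and we make no claim about solutions with radiation.
\end{remark}

\begin{remark}
For wave maps of equivariance class $k\ge3$, Hwang and Kim \cite{HK} constructed pure towers with the same exponents $\alpha_j$. They point out that the energy norm is too weak to detect the forces on the inner bubbles, and they use a higher norm and a Morawetz estimate. We follow this principle. In Theorem~\ref{thm1}, however, no higher norm is given in advance. For the energy-critical heat equation, signs and rates were classified by Kim and Merle \cite{KM} ($N\ge7$) and by Jeong and Kim \cite{JK} ($N=6$).
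\end{remark}

\subsection{Outline of the proof}
Formally, $\lam_j''=\iota_j\iota_{j+1}\omega^2\lam_j^{k-1}\lam_{j+1}^{-k}$. The difficulty is to justify all these equations at once, although their right-hand sides have very different sizes.

\step1 The outgoing part of $u_t$ solves a transport equation whose source is $O(r^{-2})u_t$. If there is no radiation, this part therefore gains one derivative.

\step2 We insert this gain in the $r^p$-weighted identity of Dafermos and Rodnianski \cite{DR}, with $p=1$. The potentials of the bubbles are handled by a compactness argument of limiting absorption type, as in \cite{Ag}. This controls the remainder in a space-time norm with the scaling of $\dot H^{3/2}$.

\step3 In that norm, the logarithmic derivatives of the scales satisfy Riccati equations with errors of a common size $\cG$. These equations lead to the Hardy-type inequality $\int\chi^2\cG^2\ll\int(\chi')^2$. Theorem~\ref{thm1} then follows by ODE arguments.

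\step4 The same inequality holds for solutions with suitable data at a finite time $T$. We prove Theorem~\ref{thm2} by solving backwards from $T$ and letting $T\to\infty$, as in \cite{Me,Ma,J2}. A degree argument replaces the shooting argument of \cite{CMM}.

\subsection{Notation}
From now on $N\ge6$, so $k\ge2$. Implicit constants depend only on $N$ and $n$. Space integrals, $\la\cdot,\cdot\ra$ and $\|\cdot\|$ refer to $L^2(r^{N-1}dr)$, and $\|H\|_*=\|H\|+\|rH_r\|$. We use freely the inequalities $\|v/r\|+\|r^kv\|_{L^\infty}\lesssim\|v_r\|$ of Hardy and Strauss. A \emph{cut-off} on an interval $J$ is a Lipschitz function $\chi(t)$ with compact support in $J$. Let
\[
\Box=\partial_t^2-\Delta,\qquad D=\partial_r+\frac{N-1}{2r},\qquad D_\pm=\partial_t\pm D,\qquad c_N=\frac{(N-1)(N-3)}4 .
\]
Then $\Box=D_+D_-+c_Nr^{-2}$. Multiplication by $r^{(N-1)/2}$ conjugates $D$ to $\partial_r$.

Let $v_{\underline\lam}=\lam^{-N/2}v(\cdot/\lam)$, $\Lambda_0=\Lambda+1$ and $L=-\Delta-f'(W)$. We have $L\Lambda W=0$. The operator $L$ has a single negative eigenvalue $-\nu^2$, with an exponentially decaying eigenfunction $\cY$, $\|\cY\|=1$. Since $\Lambda W$ does not decay exponentially, we can fix $K_0$ and $\cZ\in C_c^\infty((1/K_0,K_0))$ such that
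\[
\la\cZ,\Lambda W\ra=1,\qquad\la\cZ,\cY\ra=\la\Lambda_0\cZ,\cY\ra=0 .
\]
Given signs and scales, we put
\begin{gather*}
W_j=W_{\lam_j},\qquad U=\sum\iota_jW_j,\qquad V_j=f'(W_j),\qquad V=\sum V_j,\\
\phi_j=\iota_j(\Lambda W)_{\underline{\lam_j}},\qquad\psi_j=\iota_j(\Lambda_0\Lambda W)_{\underline{\lam_j}},\qquad \cZ_j=\iota_j\cZ_{\underline{\lam_j}},\\
\sigma_j=\iota_j\iota_{j+1},\qquad q_j=\lam_j/\lam_{j+1},\qquad z_j=q_j^{k/2}/\lam_j,\qquad y_j=\lam_j'/\lam_j .
\end{gather*}
By convention $q_0=z_0=q_n=z_n=0$. Note that $q_jz_j=q_j^{k/2}/\lam_{j+1}$, $U_t=-\sum\lam_j'\phi_j$ and $\partial_t\phi_j=-y_j\psi_j$. For a function $g(t,r)$ we set
\begin{gather*}
\Gamma g=\Delta g-Dg_t,\qquad G=\|\Gamma g\|+\|g_t/r\|+\|g_r/r\|+\|g/r^2\|,\qquad A_j=\frac{\la\phi_j,g_t\ra}{\kappa\lam_j},\\
G_{K,j}=\big\||g_r|/r+|g|/r^2\big\|_{L^2(\lam_j/K<r<K\lam_j)},\qquad G_K=\sum_jG_{K,j}.
\end{gather*}

\section{A smoothing estimate near a sum of bubbles}

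In this section $J$ is an open interval.

\subsection{The free equation}

\begin{lemma}\label{free}
Let $v,\ w/r,\ rH_1,\ H_2\in L^2_\loc(J;L^2)$ satisfy, for $r>0$,
\[
D_+v+c_Nr^{-2}w=H_1,\qquad D_-w=v+H_2 .
\]
Put $e=v^2+c_Nw^2/r^2$ and assume that $\int_{r>\rho}e\le\eps^2\rho^{-2}$ for all $\rho>0$ and $t\in J$. Then for every cut-off $\chi$,
\[
\int\chi^2\Big(\int e\Big)dt\lesssim\int\chi^2\big(\|rH_1\|^2+\|H_2\|^2\big)dt+\eps^2\int(\chi')^2dt .
\]
\end{lemma}

\begin{proof}
Both equations are transport equations with sources in $L^2_\loc$, so the chain rule applies. For $\varphi\in C_c^\infty(0,\infty)$ it gives
\[
\frac d{dt}\int\varphi e=\int\big(\varphi'v^2-c_N(\varphi r^{-2})'w^2\big)+2\int\varphi\big(vH_1+c_Nr^{-2}wH_2\big).
\]
Moreover $\int re\le\int_0^\infty\min(\int e,\eps^2\rho^{-2})\,d\rho=2\eps(\int e)^{1/2}$. By dominated convergence we may therefore take $\varphi=r$, and the first term on the right becomes $\int e$. Multiply by $\chi^2$, integrate in time and use Cauchy--Schwarz.
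\end{proof}

The weight $\varpi=(r^2+h^2)^{-1}$ satisfies $-\frac12\Delta\varpi\ge(N-4)\varpi^2$. Let $\bs v\in C(J;\cE)$ with $\Box v$ or $r\Box v$ in $L^2_\loc(J;L^2)$. Testing $\Box v$ against $\chi^2\varpi v$ gives, uniformly in $h>0$,
\begin{equation}\label{ell}
\iint\chi^2(\varpi v_r^2+\varpi^2v^2)\lesssim\iint\chi^2\big(v_t^2/r^2+\varpi|v\,\Box v|\big)+\iint|\chi\chi'|\,\varpi|vv_t| .
\end{equation}

\begin{lemma}\label{reg}
Let $\bs u\in C(J;\cE)$ solve \eqref{nlw}. Suppose that $\sup_{\rho>0}\rho\|D_-u_t\|_{L^2(r>\rho)}$ is locally bounded on $J$. Then $D_-u_t$, $u_t/r$, $u_r/r$ and $u/r^2$ belong to $L^2_\loc(J;L^2)$.
\end{lemma}

\begin{proof}
Fix $\chi$ and a small $\eta>0$. By continuity in $\cE$ there is $r_0>0$ such that $r^2f'(u)\le\eta$ for $r\le r_0$ and $t$ near $\operatorname{supp}\chi$.

Apply Lemma~\ref{free} to $w=h^{-1}(u(t+h)-u(t))$ and $v=D_-w$, with $H_1=\Box w$ and $H_2=0$. Since $w$ is a time average of $u_t$, the exterior bound holds uniformly in $h$. Also $\|rH_1\|\le C\eta\|w/r\|+C_u/r_0$, with $C_u$ independent of $h$. We absorb the first term and let $h\to0$. This gives the claim for $D_-u_t$ and $u_t/r$.

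Now use \eqref{ell} with $v=u$. Hardy's inequality for $\sqrt\varpi\,u$ gives
\[
\int\varpi uf(u)\le C\eta\int(\varpi u_r^2+\varpi^2u^2)+C_ur_0^{-2},
\]
and $\int\varpi|uu_t|\le\|u/r\|\|u_t/r\|$. Absorb again and let $h\to0$.
\end{proof}

\subsection{Properties of the linearized operator}

Let $\|\cdot\|_R$ denote the $L^2$ norm on $1/R<r<R$.

\begin{lemma}\label{lap}
For all $K>1$ and $\eta>0$ there is $R>\max(K,K_0)$ with the following property. If $\xi\in\mathbb R$, $m\in\mathbb C$, $w\in H^2(1/R,R)$ and $H=(L-\xi^2)w-m\Lambda W$, then
\[
\|w\|_K^2+\|w'\|_K^2\le\eta\,\mathcal N^2+R\big(\|H\|_R^2+|\la\cZ,w\ra|^2\big),
\]
where $\mathcal N^2=|m|^2+\|w/r^2\|_R^2+\|w'/r\|_R^2+\xi^2\|w/r\|_R^2+\xi^2\|(D-i\xi)w\|_R^2$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence along which $R\to\infty$, the left side equals $1$, $\mathcal N$ is bounded, $\|H\|_R\to0$ and $\la\cZ,w\ra\to0$. We pass to subsequences without comment. For $\xi\ne0$ put $\Psi=r^{(N-1)/2}(w+m\xi^{-2}\Lambda W)$, so that
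\begin{equation}\label{Psi}
\Psi''+\xi^2\Psi=(c_Nr^{-2}-f'(W))\Psi-r^{(N-1)/2}H .
\end{equation}

Suppose that $|\xi|\to\infty$. Then $\Psi$ and $\Psi'-i\xi\Psi$ tend to $0$ in $L^2_\loc(0,\infty)$. By \eqref{Psi}, so does the derivative of $e^{-i\xi r}(\Psi'+i\xi\Psi)$. Hence $r^{(N-1)/2}|w'|$ converges in $L^2_\loc$ to a constant, which is nonzero by the normalization. As $\int_0^1r^{-2}dr=\infty$, this contradicts the bound on $\|w'/r\|_R$.

So $\xi$ converges. Then $w$ is bounded in $H^2_\loc$ and converges in $H^1_\loc$. The limit satisfies $w\ne0$, $(L-\xi^2)w=m\Lambda W$, $\la\cZ,w\ra=0$, and $\mathcal N<\infty$ with $R=\infty$.

If $\xi\neq0$, then $\Psi$ solves \eqref{Psi} with $H=0$. Since $w/r^2\in L^2$, it is the solution regular at $0$, hence a complex multiple of a real function. At infinity $\Psi=c_+e^{i\xi r}+c_-e^{-i\xi r}+o(1)$, with the corresponding expansion for $\Psi'$, and thus $|c_+|=|c_-|$. The condition $\Psi'-i\xi\Psi\in L^2(1,\infty)$ gives $c_-=0$. So $\Psi=0$.

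If $\xi=0$, test $Lw=m\Lambda W$ against $\Lambda W$, smoothly truncated at $r\sim\rho$ and $r\sim1/\rho$. The commutator terms vanish as $\rho\to0$, because $w/r^2$, $\Lambda W$ and $r(\Lambda W)'$ are in $L^2$. Thus $m=0$, and $w$ is the regular solution of $Lw=0$.

In both cases $w$ is a multiple of $\Lambda W$. Then $\la\cZ,w\ra=0$ forces $w=0$, a contradiction.
\end{proof}

\subsection{The main linear estimate}

\begin{proposition}\label{lin}
Let the $\lam_j$ be positive Lipschitz functions on $J$, let $\bs g\in C(J;\cE)$, and assume that $G,\|F\|_*\in L^2_\loc(J)$. Suppose that on $J$
\begin{gather}
\Box g-Vg=\sum m_j(t)\phi_j+F,\qquad\la\cZ_j,g\ra=0,\label{h1}\\
\|\bs g\|_\cE+\sum\big(|\lam_j'|+q_j^{k/2}\big)+\sup_{\rho>0}\rho\|\Gamma g\|_{L^2(r>\rho)}\le\eps,\label{h2}\\
\sum|m_j|\lesssim G_{K_0}+\eps G+\|F\|.\label{h3}
\end{gather}
If $\eps$ is small enough, then for every cut-off $\chi$,
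\[
\int\chi^2\Big(G^2+\sum A_j^2\Big)dt\lesssim\int\chi^2\|F\|_*^2\,dt+\eps^2\int(\chi')^2dt .
\]
\end{proposition}

\begin{proof}
\step1 We have the identities
\[
D_+\Gamma g+c_Nr^{-2}g_t=-D\Box g,\qquad D_-g_t=\Gamma g+\Box g .
\]
Apply Lemma~\ref{free} to $(v,w)=(\Gamma g,g_t)$. Then apply \eqref{ell} to $g$, using $\int r^{-2}|gg_t|\le\eps G$. This yields
\begin{equation}\label{s1}
\int\chi^2G^2\lesssim\int\chi^2\|\Box g\|_*^2+\eps^2\int(\chi')^2 .
\end{equation}
Since $V_j+r|\partial_rV_j|\lesssim r^{-2}\min(r/\lam_j,\lam_j/r)^2$, we have, uniformly in $K\ge K_0$,
\begin{equation}\label{s2}
\|\Box g\|_*\lesssim G_K+(K^{-2}+\eps)G+\|F\|_* .
\end{equation}
Also $\|D_-g_t\|+\sum|m_j|\lesssim\widetilde G:=G+\|F\|$.

\step2 Fix $j$, $K$ and $\eta>0$. We claim that there are $M$ and $C$ such that, for $\eps$ small,
\begin{equation}\label{window}
\int_{I/2}G_{K,j}^2\le\eta\int_IG^2+C\int_I\|F\|^2
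\end{equation}
whenever $I=\{|t-t_1|<M\lam_j(t_1)\}\subset J$. Here $I/2$ is the concentric interval of half the length.

Rescale so that $\lam_j(t_1)=1$. Then $|\lam_j-1|\le M\eps$ on $I$. Let $R$ be given by Lemma~\ref{lap} for $2K$ and a small $\eta'$. Let $\theta\in C_c^\infty(I)$ equal $1$ on $I/2$, with $M|\theta'|+M^2|\theta''|\lesssim1$. The function $v=\theta g$ solves $v_{tt}+Lv=\iota_j\theta m_j\Lambda W+H$, where
\[
H=2\theta'g_t+\theta''g+\theta\Big[(V-f'(W))g+m_j(\phi_j-\iota_j\Lambda W)+\sum_{i\ne j}m_i\phi_i+F\Big].
\]
Therefore
\[
\|H\|_R+|\la\cZ,v\ra|\le C_R(M^{-1}+o(1))\widetilde G+\|F\|,
\]
where $o(1)\to0$ as $\eps\to0$ with $R$ and $M$ fixed. Apply Lemma~\ref{lap} to the Fourier transform of $v$ in time, and integrate in $\xi$. The last term of $\mathcal N^2$ corresponds to $\|D_-v_t\|_R^2$. So by Plancherel $\int\mathcal N^2d\xi\lesssim\int_I\widetilde G^2$ as soon as $M$ is large in terms of $R$. Choosing $\eta'$, then $M$, then $\eps$, we obtain \eqref{window}.

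\step3 Extend $\chi$ by zero. Cover its support by intervals $I/2$ as above, with successive centres $t_{l+1}=t_l+\frac12M\lam_j(t_l)$. Since $M\eps$ is small, the overlap of the intervals $I$ is bounded by an absolute constant. On each $I$ we have
\[
\chi^2\le2\inf_I\chi^2+2|I|\int_I(\chi')^2 .
\]
If the infimum is positive, then $I\subset J$ and we use \eqref{window} for the first term. For the second term we use $G_{K,j}\lesssim K\eps/\lam_j$. Summing over $I$ and $j$ gives
\[
\int\chi^2G_K^2\le C\eta\int\chi^2G^2+C_{K,\eta}\Big(\int\chi^2\|F\|^2+\eps^2\int(\chi')^2\Big).
\]
Take $K$ large and $\eta$ small. With \eqref{s1} and \eqref{s2}, this proves the bound for $G$.

\step4 If $N\ge7$, then $r\Lambda W\in L^2$ and $|A_j|\lesssim G$. For $N=6$ this fails by a logarithm, and we use almost orthogonality in time instead. Put $\lam=\lam_j=2^{l_0}$, $A=A_j$ and $\Phi=\phi_j/(\kappa\lam)$. The tail $r^{-4}$ of $\Phi$ does not depend on $\lam$, and
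\[
|\Phi|+r|\Phi_r|\lesssim(\lam+r)^{-4},\qquad|\Phi_t|\lesssim\lam(\lam+r)^{-6}.
\]
Let $(\zeta_l)_{l\in\mathbb Z}$ be a smooth partition of unity with $\zeta_l$ supported in $r\sim2^l$. Set $A^l=\la\zeta_l\Phi,g_t\ra$ and $B^l=\la\zeta_l\Phi,g\ra$. Let $G^l$ and $\eps^l$ be the norms in $L^2(r\sim2^l)$ of $|D_-g_t|+|g_t|/r+|g|/r^2$ and of $g_t$. Writing $g_{tt}=D_-g_t+Dg_t$ and integrating by parts in $r$, we get
\begin{gather*}
|A^l|\lesssim\min(1,2^{l-l_0})G^l,\qquad |A^l|\lesssim2^{-l}\eps^l,\qquad|(A^l)'|\lesssim2^{-l}G^l,\\
|B^l|\lesssim2^lG^l,\qquad|(B^l)'-A^l|\lesssim2^{-|l-l_0|}G .
\end{gather*}
By Schur's test, $\mathcal B=\sum_{l<l'}B^lA^{l'}$ satisfies $|\mathcal B|\lesssim\eps\widetilde G$. Moreover $|\sum_{l'>l}A^{l'}|\lesssim|A|+(1+|l-l_0|)\widetilde G$, so
\[
\mathcal B'=\sum_{l<l'}A^lA^{l'}+O(\widetilde G^2+\widetilde G|A|)=\tfrac12A^2+O(\widetilde G^2+\widetilde G|A|).
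\]
Integrating against $\chi^2$ gives $\int\chi^2A^2\lesssim\int\chi^2\widetilde G^2+\eps^2\int(\chi')^2$.
\end{proof}

\section{Rigidity of pure multi-bubbles}

\subsection{Modulation near a sum of bubbles}

Let $\bs u(t)$ be a solution which stays close to sums $(U,0)$ with small ratios $q_j$. As in \cite{J1,JL}, the implicit function theorem gives unique nearby scales, depending continuously on $u(t)$, such that
\[
u=U+g,\qquad\la\cZ_j,g\ra=0 .
\]
For a pure $n$-bubble they are asymptotically equivalent to the scales in \eqref{pure}. We set
\begin{gather*}
d=\|g_r\|+\|u_t\|+\sum q_j^{k/2},\qquad S=\sum(\lam_jy_j^2+q_jz_j),\qquad\cG=G+S+\sum|A_j|,\\
p_j=y_j-A_j,\qquad b_j=\lam_jp_j,\qquad Q_j=|p_j|+z_j .
\end{gather*}
In particular $|y_j-p_j|\le\cG$. We assume that $d$ is small, and $o(1)$ denotes a quantity which tends to $0$ with $d$.

Differentiating the orthogonality conditions gives
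\begin{equation}\label{mod}
\sum_i\lam_i'\la\cZ_j,\phi_i\ra-\iota_jy_j\la(\Lambda_0\cZ)_{\underline{\lam_j}},g\ra=-\la\cZ_j,u_t\ra .
\end{equation}
The matrix of this system for $(\lam_i')$ is $\mathrm{Id}+o(1)$. Hence $\lam_j\in C^2$ and $|\lam_j'|+|b_j|+\|g_t\|\lesssim d$. The remainder solves \eqref{h1} with
\[
m_j=\lam_j'',\qquad F=F_0-\sum\lam_jy_j^2\psi_j,\qquad F_0=f(u)-\sum\iota_jf(W_j)-Vg .
\]

\begin{lemma}\label{modlem}
We have
\begin{gather}
\|F\|_*\lesssim d^{1/k}G+S,\qquad\sum|\lam_j''|\lesssim G_{K_0}+dG+\|F\|,\label{Fest}\\
\|r(D_-u_t-\Gamma g)\|\lesssim d,\label{Gam}\\
p_j'=\sigma_j\omega^2z_j^2-p_j^2+e_j,\qquad|e_j|\le o(z_j^2)+C\cG(\cG+Q_j).\label{ric}
\end{gather}
\end{lemma}

\begin{proof}
The bound on $F$ follows from \eqref{a4}. Next, differentiate $\la\cZ_j,g\ra=0$ twice. We have
\[
|\la\partial_t\cZ_j,g_t\ra|+|\la\partial_t^2\cZ_j,g\ra|\lesssim d(G+|\lam_j''|),\qquad
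\la\cZ_j,g_{tt}\ra=\sum_i\lam_i''\la\cZ_j,\phi_i\ra+O(G_{K_0}+\|F\|).
\]
This gives the bound on $\lam_j''$. Estimate \eqref{Gam} follows from \eqref{a2}, \eqref{a3} and the identity
\[
D_-u_t-\Gamma g=F_0+Vg+\sum\lam_j'D\phi_j .
\]

To prove \eqref{ric}, differentiate $\kappa b_j=\kappa\lam_j'-\la\phi_j,g_t\ra$. Since $(\Delta+V_j)\phi_j=0$ and $\la\phi_j,\psi_j\ra=0$,
\[
\kappa b_j'=-\Big\la\phi_j,f(u)-\sum\iota_if(W_i)-V_jg\Big\ra-\sum_{i\ne j}\la\phi_j,\lam_i''\phi_i-\lam_iy_i^2\psi_i\ra+y_j\la\psi_j,g_t\ra .
\]
The first term is computed in \eqref{a5}. By \eqref{a1} and \eqref{Fest}, the second is
\[
O\big((q_j^{k/2}+q_{j-1}^{k/2})\cG\big)=O\big(\lam_j(z_j+\cG)\cG\big).
\]
For the third, $(\Lambda_0+k-1)\Lambda W=O((1+r)^{-2k-2})$, so $|\la\psi_j,g_t\ra|\lesssim\lam_j(|A_j|+G)$. Finally $p_j'=b_j'/\lam_j-p_jy_j$ and $y_j=p_j+O(\cG)$.
\end{proof}

We will often use \eqref{ric} in the following form: for any fixed $\eta>0$, $|e_j|\le\eta Q_j^2+C_\eta\cG^2$ when $d$ is small.

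\begin{lemma}\label{energy}
Let $\cP=\sum q_j^k+\int Vg^2$. Then
\begin{gather}
E(\bs u)-nE(\bs W)=\tfrac12\Big(\|u_t\|^2+\|g_r\|^2-\int Vg^2\Big)+O\Big(d\sum q_j^{k/2}\Big)+o(d^2),\label{E1}\\
d^2\lesssim|E(\bs u)-nE(\bs W)|+\cP,\qquad\cP\lesssim\lam_n^2\cG^2,\qquad|\cP'|\lesssim\lam_n\cG^2,\label{E2}\\
q_j^k(|y_j|+|y_{j+1}|)\lesssim\lam_{j+1}\cG^2\qquad(j<n).\label{E3}
\end{gather}
\end{lemma}

\begin{proof}
Expand $E$ around $(U,0)$. By \eqref{a1}, $E(U,0)-nE(\bs W)=O(\sum q_j^k)$. The linear term is bounded using \eqref{a3}, and the remainder using \eqref{a2}. This gives \eqref{E1} and the first part of \eqref{E2}.

Estimate \eqref{E3} follows from $q_j^{k/2}\le\lam_{j+1}S$ and $q_j^{k/2}|y_j|\le\lam_jz_j^2+\lam_jy_j^2\le S$. The rest of \eqref{E2} follows from \eqref{E3} and the bounds $V_j\lesssim\min(\lam_j^2r^{-4},\lam_jr^{-3})$ and $|\partial_tV_j|\lesssim\lam_jr^{-4}$.
\end{proof}

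\subsection{Solutions without outgoing radiation}

Let $\eta_0>0$ be a small constant, fixed in the next proof. Truncating $\cY$ near $0$ and $\infty$, we choose $\widetilde\cY\in C_c^\infty(0,\infty)$, equal to $\cY$ on $(1/K_0,K_0)$, with
\[
\|\widetilde\cY-\cY\|_{H^1}+\|(L+\nu^2)\widetilde\cY\|_*\le\eta_0 .
\]
We treat two classes of solutions together. In both, $\eps:=\sup_Jd$ is assumed to be sufficiently small.

\smallskip\noindent
\textbf{(P)} $\bs u$ is a pure $n$-bubble and $J=(t_0,T_+)$.

\smallskip\noindent
\textbf{(T)} $\bs u$ is defined on $[0,T]$, $J=(0,T]$, and for some scales $\lam_j$ and some $\mu\in\mathbb R^n$,
\begin{equation}\label{data}
\begin{gathered}
u(T)=U+\sum\mu_j\lam_j\widetilde\cY_{\underline{\lam_j}},\qquad u_t(T)=\dot g-\sum\beta_j\phi_j,\\
\text{where}\quad\dot g=-\nu\sum\mu_j\widetilde\cY_{\underline{\lam_j}},\qquad\beta_j=\kappa^{-1}\la\phi_j,\dot g\ra .
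\end{gathered}
\end{equation}

In case (T), a cut-off on $J$ need not vanish at $T$. Functions in \eqref{data} with different indices $j$, other than $W_j$ and $\phi_j$, have disjoint supports, and $\widetilde\cY$ is orthogonal to $\cZ$ and $\Lambda_0\cZ$. So the $\lam_j$ in \eqref{data} are the modulated scales, and \eqref{mod} gives $\lam_j'(T)=\beta_j$. Consequently
\begin{equation}\label{pT}
g_t(T)=\dot g,\qquad p_j(T)=0 .
\end{equation}

\begin{proposition}\label{hardy}
In cases (P) and (T), every cut-off $\chi$ on $J$ satisfies
\begin{align}
\int\chi^2\cG^2&\lesssim\eps^{4/k}\int(\chi')^2,\label{H1}\\
\int\chi^2p_j^2&\lesssim\int\chi^2z_j^2+\int(\chi')^2,\label{H2}\\
\int\chi^2Q_j^2&\lesssim\int(\chi')^2\qquad\text{if $N\ge7$ or $\sigma_j=-1$.}\label{H3}
\end{align}
\end{proposition}

\begin{proof}
\step{1 -- Gain of one derivative} For $r>0$, in the sense of distributions,
\[
D_+(D_-u_t)=(f'(u)-c_Nr^{-2})u_t=O(r^{-2})u_t .
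\]
Fix $t\in J$ and $\rho>0$, and integrate along outgoing rays up to a time $T'>t$. On $r>\rho$, this writes $D_-u_t(t)$ as the sum of two terms. The first is the translate of $D_-u_t(T')$, taken from the region $r>\rho+T'-t$. The second has $L^2$ norm at most
\[
C\int_t^{T'}\frac{\|u_t(s)\|}{(\rho+s-t)^2}\,ds\lesssim\frac\eps\rho .
\]

In case (P), let $T'\to T_+$. By \eqref{pure}, the norms of $u_t$, $u_r$ and $u/r$ in $L^2(r>\rho+T'-t)$ at time $T'$ tend to $0$. Since $D_-u_t=\Delta u-Du_t+f(u)$, the first term tends to $0$ in distributions. In case (T), take $T'=T$. By \eqref{Gam} and \eqref{data}, $\|rD_-u_t(T)\|\lesssim\eps$. In both cases, using \eqref{Gam} again,
\begin{equation}\label{ext}
\|D_-u_t\|_{L^2(r>\rho)}+\|\Gamma g\|_{L^2(r>\rho)}\lesssim\eps/\rho\qquad(t\in J,\ \rho>0).
\end{equation}
Lemma~\ref{reg} now gives $G\in L^2_\loc(J)$.

In case (T) this includes the endpoint $T$. Indeed, near $r=0$ the data are smooth and $u(T)\ne0$. By finite speed of propagation, $u$ is smooth near $(T,0)$. Combined with the transport equation, this shows that the hypothesis of Lemma~\ref{reg} holds slightly beyond $T$.

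\step{2 -- The linear estimate} We claim that
\begin{equation}\label{R3}
\int\chi^2\cG^2\lesssim\int\chi^2S^2+\eps^2\int(\chi')^2 .
\end{equation}
In case (P) this follows from Proposition~\ref{lin}, \eqref{Fest} and \eqref{ext}, after absorbing the term $d^{1/k}G$.

In case (T), we define for $t>T$
\[
\lam_j(t)=\lam_j(T),\qquad m_j=0,\qquad g(t)=\sum\mu_j\lam_je^{-\nu(t-T)/\lam_j}\widetilde\cY_{\underline{\lam_j}} .
\]
By \eqref{pT}, $\bs g$ is continuous at $T$. So \eqref{h1}--\eqref{h3} hold on $(0,\infty)$, with $C\eps$ in place of $\eps$ and with $F=\Box g-Vg$ for $t>T$. For these times
\[
\|F\|_*\lesssim(\eta_0+o(1))\sum|\mu_j|\lam_j^{-1}e^{-\nu(t-T)/\lam_j}\lesssim(\eta_0+o(1))G .
\]
We fix $\eta_0$ small enough for this term to be absorbed in Proposition~\ref{lin}. Extend $\chi$ by $\chi(T)(1-(t-T)/M)_+$ and let $M\to\infty$. This gives \eqref{R3}.

\step{3 -- The Riccati equations} Put $\cX=\int((\chi')^2+\chi^2\cG^2)$, which is finite. We have $S\lesssim\eps\cG+\sum(|b_jp_j|+q_jz_j)$. By \eqref{R3}, estimate \eqref{H1} will follow from
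\begin{equation}\label{goal}
\int\chi^2(b_j^2p_j^2+q_j^2z_j^2)\lesssim\eps^{4/k}\cX\qquad(1\le j\le n).
\end{equation}
In the integrations by parts below, the boundary terms at $T$ vanish by \eqref{pT}.

Integrating \eqref{ric} against $\chi^2$ gives
\begin{equation}\label{A}
\int\chi^2p_j^2\lesssim\int\chi^2z_j^2+\cX .
\end{equation}
If $j=n$ or $\sigma_j=-1$, the same computation gives
\begin{equation}\label{B}
\int\chi^2Q_j^2\lesssim\cX .
\end{equation}
Note that \eqref{B} implies \eqref{goal}, since $|b_j|+q_j\lesssim\eps^{2/k}$. It remains to consider $\sigma_j=1$.

Let $N\ge7$. Then $z_j'=z_j(\gamma y_j-\frac k2y_{j+1})$ with $\gamma=\frac k2-1>0$. Set
\[
\Theta=\max\big(-\tfrac\omega2z_j,\ \min(p_j,\tfrac\omega2z_j)\big).
\]
Where $|p_j|<\frac\omega2z_j$, we have $\Theta'\ge\frac34\omega^2z_j^2-|e_j|$. Almost everywhere else, $\Theta'\ge\frac\omega2z_j(\gamma|p_j|-C\cG-C|p_{j+1}|)$. Thus
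\[
\Theta'\ge cz_j^2-C(\cG^2+p_{j+1}^2),\qquad|\Theta|\lesssim z_j,
\]
and so $\int\chi^2z_j^2\lesssim\cX+\int\chi^2p_{j+1}^2$. By \eqref{A} and downward induction, \eqref{B} holds for every $j$.

Let $N=6$. Then $z_j=1/\lam_{j+1}$, so $|y_{j+1}|\lesssim\eps z_j$ and $b_jz_j=q_jp_j$. From \eqref{ric},
\begin{align*}
(q_j^2p_j)'&=q_j^2\big(2(y_j-y_{j+1})p_j+p_j'\big)\ge q_j^2(cQ_j^2-C\cG^2),\\
(b_j^2p_j)'&=b_j^2(2y_jp_j+3p_j')\le-\tfrac12b_j^2p_j^2+Cq_j^2p_j^2+Cb_j^2\cG^2 .
\end{align*}
The first inequality gives $\int\chi^2q_j^2Q_j^2\lesssim\eps^2\cX$. The second then gives $\int\chi^2b_j^2p_j^2\lesssim\eps^2\cX$.

This proves \eqref{goal} and \eqref{H1}. In particular $\cX\lesssim\int(\chi')^2$, so \eqref{A} and \eqref{B} become \eqref{H2} and \eqref{H3}.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
We apply Proposition~\ref{hardy} in case (P), with $t_0$ arbitrarily close to $T_+$.

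\step{1 -- The largest scale} Since $d\to0$, \eqref{E1} gives $E(\bs u)=nE(\bs W)$. By \eqref{E2}, $d\lesssim\lam_n\cG$, and hence $|y_n|\lesssim\cG$.

On an interval $I$ where $\tau$ varies by a factor $2$, \eqref{H1} gives $\int_I\cG^2=o(1/\tau)$. So $\int_I|y_n|=o(1)$, and $\lam_n=\tau^{o(1)}$. If $T_+<\infty$, this contradicts $\lam_n\ll\tau$. Therefore $T_+=\infty$.

As $\cP\to0$, \eqref{E2} yields $d(t)^2\lesssim\int_t^\infty\lam_n\cG^2\le t^{-1+o(1)}$. Inserting this in \eqref{H1}, we find $c>0$ such that, for large $t$,
\begin{equation}\label{decay}
\int_t^\infty\cG^2\le t^{-1-c},\qquad\int_t^\infty\cG<\infty .
\end{equation}
Thus $\lam_n\to\lam_\infty\in(0,\infty)$, and $\lam_j\to0$ for $j<n$.

\step{2 -- The signs} Suppose that $\sigma_j=-1$ for some $j<n$. By \eqref{ric}, $p_j'\le C\cG^2$. By \eqref{H3}, $p_j\to0$ along some sequence of times tending to infinity. Hence $p_j(t)\ge-Ct^{-1-c}$. It follows that $y_j\ge p_j-\cG$ is bounded below by an integrable function, which contradicts $\lam_j\to0$. So all the signs are equal.

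\step{3 -- The rates for $N\ge7$} We prove by downward induction that
\[
y_j=-(\alpha_j+o(1))/t+O(\cG).
\]
This holds for $j=n$. Assume it for $j+1$. Put $s=\log t$, $P=tp_j$, $Z=\omega tz_j$ and $\alpha=\alpha_j$. With $\gamma=\frac k2-1$ we have $\gamma\alpha=1+\frac k2\alpha_{j+1}$, so
\begin{equation}\label{sys}
P_s=P-P^2+Z^2+\epsilon_1,\qquad Z_s=Z\big(\gamma(P+\alpha)+\epsilon_2\big).
\end{equation}
By \eqref{H3}, $P$ and $Z$ are bounded in $L^2(s,s+1)$. By \eqref{ric} and \eqref{decay}, $\epsilon_1$ and $\epsilon_2$ tend to $0$ in $L^1(s,s+1)$. Hence $P$ and $Z$ are bounded. Every sequence of their translates, with shifts tending to infinity, has a subsequence converging locally uniformly to a bounded solution on $\mathbb R$ of \eqref{sys} with $\epsilon_1=\epsilon_2=0$.

If $Z$ vanishes at some point for such a limit, then $Z\equiv0$ and $0\le P\le1$. It follows that $Z(s+1)\ge e^{\gamma\alpha/2}Z(s)$ whenever $s$ is large and $Z(s)$ is small. Since $\log Z$ has bounded oscillation on unit intervals, $\liminf Z>0$.

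For every limit, therefore, $w=\log(Z/\sqrt{\alpha(\alpha+1)})$ is bounded. It solves
\[
w''=\gamma\alpha(\alpha+1)(e^{2w}-1)+w'(1+2\alpha-w'/\gamma).
\]
After passing to a further limit of translates, we may assume that the supremum of $w$ is attained. The equation shows that it is not positive. Likewise the infimum is not negative. So $w=0$.

We conclude that $P\to-\alpha_j$, which closes the induction, and that
\[
\omega^2t^2\lam_j^{k-2}\lam_{j+1}^{-k}=Z^2\to\alpha_j(\alpha_j+1).
\]
This gives the stated rates.

\step{4 -- The rates for $N=6$} Fix $j<n$ and put $P=\lam_{j+1}p_j$ and $s=\int^tdt/\lam_{j+1}$. Then $s\to\infty$. For any $\eta>0$ and all large $s$, \eqref{ric} gives
\[
|P_s-\omega^2+P^2|\le\eta(1+P^2)+C_\eta\lam_{j+1}^2\cG^2 .
\]
The last term is integrable in $s$ by \eqref{decay}. If $P$ were below $-\omega$ by a fixed amount at arbitrarily late times, it would blow up. If it is above $-\omega$ by a fixed amount at arbitrarily late times, it tends to $\omega$. Hence $P\to\pm\omega$.

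Now $\log q_j=\int(P+o(1))\,ds+O(1)$ tends to $-\infty$. Therefore
\[
P\to-\omega,\qquad\log(1/q_j)=(\omega+o(1))s .
\]
For $j=n-1$ we have $s=(1+o(1))t/\lam_\infty$. For $j\le n-2$, the result for $j+1$ gives
\[
(1/q_{j+1})'=(\omega+o(1))/\lam_{j+1}+O(\cG)/q_{j+1}.
\]
Since $\cG$ is integrable, $1/q_{j+1}=(\omega+o(1))s$. This completes the proof.
\end{proof}

\section{Existence of pure multi-bubbles}

Take all $\iota_j=1$. We use the local theory of \cite{BCLPZ}: solutions depend continuously on their data, and they exist, with bounded Strichartz norms, on any interval where the free evolution has small Strichartz norm. This has the following standard consequence (compare \cite[Appendix A]{J2}). Suppose that, on a bounded interval, a solution stays within a small distance of a compact set of sums of $n$ bubbles. Then it extends beyond that interval, and its Strichartz norms are bounded in terms of the compact set and the length of the interval. The required smallness does not depend on the compact set. In particular, weak limits of such solutions are solutions.

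\subsection{A priori estimates}

Let $\delta>0$ be small, let $\bar q>0$ be small in terms of $\delta$, and put $\bar\lam_j=\bar q^{\,n-j}$. Define
\[
a_j^\pm=\la\cY_{\underline{\lam_j}},\ \nu g/\lam_j\pm u_t\ra .
\]
For the data \eqref{data}, $(a_j^-(T))_j$ is a linear function of $\mu$ whose matrix is close to $2\nu\,\mathrm{Id}$.

\begin{proposition}\label{apriori}
Let $\bs u$ be of class (T), with $d<\delta$ on $[0,T]$. Suppose that
\begin{equation}\label{bvp}
\lam_j(0)=\bar\lam_j,\qquad a_j^-(0)=0\qquad(1\le j\le n).
\end{equation}
Then for $0\le t\le T$,
\[
d(t)\le\delta/2,\qquad d(t)\lesssim(1+t)^{-1/4},\qquad\lam_n(t)\lesssim(1+t)^{1/2}.
\]
Moreover, for each $t_1$, the scale $\lam_1$ has a positive lower bound on $[0,\min(t_1,T)]$ which is independent of $T$ and $\bs u$.
\end{proposition}

\begin{proof}
\step{1 -- Bounds on the scales} Let $\eta=\delta^{2/k}$. By \eqref{H1},
\begin{equation}\label{tail}
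\int_t^T\cG^2\lesssim\eta^2/t .
\end{equation}
By \eqref{ric}, $p_j'\ge-2p_j^2-C\cG^2$. Since $p_j(T)=0$, the positive part of $p_j$ satisfies
\[
p_j^+(t)\le2\int_t^T(p_j^+)^2+C\eta^2/t .
\]
A continuity argument, backwards from $T$, gives $p_j\le\eta/t$. Hence $\log\lam_j$ increases by at most $C\eta$ on any interval contained in some $[t,2t]$. Also $\lam_j\sim\bar\lam_j$ on $[0,\bar\lam_j]$, because $|\lam_j'|\lesssim\delta$. Therefore
\begin{equation}\label{up}
\lam_j(t)\lesssim\bar\lam_j(1+t/\bar\lam_j)^{1/2}.
\end{equation}

The lower bounds follow by downward induction on $j$, for all $t_1$ at once. We have $z_n=0$ and $z_j\le1/\lam_{j+1}$. So \eqref{H1}, \eqref{H2} and the induction hypothesis on $[0,\min(t_1+1,T)]$ bound the integral of $y_j^2$ over $[\bar\lam_j,\min(t_1,T)]$. This bounds $\log\lam_j$.

\step{2 -- Bounds on the ratios} For $t\le\bar\lam_{j+1}$, \eqref{up} gives $q_j\lesssim\bar q^{1/2}$. For larger $t$, consider $h=q_j^k/\lam_{j+1}$. We have $h\le\lam_{j+1}\cG^2\lesssim t\cG^2$ on $[t/2,t]$, and $|h'|\lesssim\cG^2$ by \eqref{E3}. So $h(t)\lesssim\int_{t/2}^t\cG^2\lesssim1/t$, and
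\[
q_j^{k+1}=\lam_jh\lesssim(\bar\lam_j/t)^{1/2}\le\bar q^{1/2}.
\]
Taking $\bar q$ small enough, we obtain $\sum q_j^{k/2}\le\delta^2$ on $[0,T]$.

\step{3 -- The stable and unstable modes} We have $g_t=u_t+\sum\lam_i'\phi_i$ and $u_{tt}=\Delta g+Vg+F_0$. We also have $\la\cY,\Lambda W\ra=0$, and $\|rF_0\|=o(\delta)$ by \eqref{a2}, \eqref{a3} and Step 2. Differentiating $a_j^\pm$, we get
\[
\big|(a_j^\pm)'\mp\nu a_j^\pm/\lam_j\big|\le o(\delta)/\lam_j ,
\]
where $o(\delta)/\delta\to0$ as $\delta\to0$. Integrating forwards from $a_j^-(0)=0$ gives $a_j^-=o(\delta)$ on $[0,T]$. Hence $\mu=o(\delta)$ and $d(T)=o(\delta)$, so $E(\bs u)-nE(\bs W)=o(\delta^2)$. Integrating backwards from $T$ then gives $a_j^+=o(\delta)$.

By \cite[Lemma 2.1]{J1}, every radial $v\in\dot H^1$ satisfies
\[
\la v,Lv\ra\ge c\|v_r\|^2-C\big(\la\cZ,v\ra^2+\la\cY,v\ra^2\big).
\]
Choose logarithmic cut-off functions $\zeta_j(r)$ with $\sum\zeta_j^2=1$ and $r|\zeta_j'|=o(1)$, such that $\zeta_j=1$ for $|\log(r/\lam_j)|\le\frac14|\log\max_iq_i|$. Apply the rescaled inequality to $\zeta_jg$ and sum over $j$. The localization errors are $o(\|g_r\|^2)$ by Hardy's inequality, so
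\[
\|g_r\|^2-\int Vg^2\ge c'\|g_r\|^2-C\sum(a_j^++a_j^-)^2 .
\]
Now \eqref{E1} gives $d=o(\delta)$, and in particular $d\le\delta/2$.

\step{4 -- Decay} For $1\le t\le T$, estimates \eqref{E2}, \eqref{tail} and \eqref{up} give
\[
\cP(t)\lesssim\frac1t\int_{t/2}^t\cP+\int_{t/2}^t|\cP'|\lesssim t^{-1/2}.
\]
By \eqref{data} and \eqref{E1}, $|E(\bs u)-nE(\bs W)|\lesssim d(T)^2\lesssim\cP(T)\lesssim T^{-1/2}$. Using \eqref{E2} once more, we get $d(t)^2\lesssim t^{-1/2}$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Parametrize the data \eqref{data} by $x=((\log\lam_j)_j,\mu)\in\mathbb R^{2n}$. Let $\Omega$ be the set of $(T,x)\in[0,\infty)\times\mathbb R^{2n}$ for which the solution with these data at time $T$ exists on $[0,T]$ and satisfies $d<\delta$ there. The set $\Omega$ is relatively open, and the map
\[
\Xi(T,x)=\big(\log(\lam_j(0)/\bar\lam_j),\ a_j^-(0)\big)_{1\le j\le n}\in\mathbb R^{2n}
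\]
is continuous on it. Its zeros are the solutions of \eqref{bvp}.

For each $T_0$, the zeros with $T\le T_0$ form a compact subset of $\Omega$. Indeed, by Proposition~\ref{apriori} their parameters are bounded, their scales stay in a compact subset of $(0,\infty)$, and they satisfy $d\le\delta/2$. By the local theory recalled above, any limit of their parameters belongs to $\Omega$.

The map $\Xi(0,\cdot)$ has exactly one zero, given by $\lam_j=\bar\lam_j$ and $\mu=0$, and this zero is nondegenerate. By the homotopy invariance of the Brouwer degree, $\Xi(T,\cdot)$ has a zero for every $T>0$.

Take such solutions for a sequence $T\to\infty$. Their scales are uniformly Lipschitz and locally uniformly bounded below. Along a subsequence, the scales converge locally uniformly to positive functions $\lam_j(t)$, and the solutions converge weakly to a solution $\bs u$ on $[0,\infty)$. By Proposition~\ref{apriori} and weak lower semicontinuity,
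\[
\Big\|\bs u(t)-\sum\bs W_{\lam_j(t)}\Big\|_\cE+\sum q_j(t)^{k/2}\lesssim(1+t)^{-1/4},\qquad\lam_n(t)\lesssim(1+t)^{1/2}.
\]
Thus $\bs u$ is a pure $n$-bubble.
\end{proof}

\appendix
\section{Elementary lemmas}

Interaction estimates of the following kind are standard, see \cite{JL}. We prove them in the form used above. Let $u=U+g$ and $\cI=f(U)-\sum\iota_jf(W_j)$. Assume that $\|g_r\|+\sum q_j^{k/2}\le d\ll1$.

\begin{lemma}
For $i\neq l$ put $q_{il}=\min(\lam_i/\lam_l,\lam_l/\lam_i)$. Then
\begin{gather}
\int f(W_i)W_l\lesssim q_{il}^k,\qquad\int|\phi_i|(|\phi_l|+|\psi_l|)\lesssim q_{il}^{k-1},\label{a1}\\
r^2|f'(U+\theta g)-V|\lesssim d^{2/k}\qquad(0\le\theta\le1),\label{a2}\\
\|r\cI\|\lesssim\sum q_j^{k/2},\label{a3}\\
\|F_0\|_*\lesssim d^{1/k}G+\sum q_jz_j,\label{a4}\\
-\frac1{\kappa\lam_j}\la\phi_j,\ \cI+f(u)-f(U)-V_jg\ra=(\sigma_j\omega^2+o(1))z_j^2+O\big(G^2+Gz_j+q_{j-1}^2z_{j-1}^2\big).\label{a5}
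\end{gather}
\end{lemma}

\begin{proof}
\step1 The integral $\int f(W_i)W_l=\int\nabla W_i\cdot\nabla W_l$ is symmetric in $i$ and $l$. For $i<l$ it is at most $\|f(W_i)\|_{L^1}\|W_l\|_{L^\infty}\lesssim q_{il}^k$. For the second part of \eqref{a1}, note that $|\phi_i|+|\psi_i|\lesssim W_i/\lam_i$, and use $W_i\lesssim\lam_i^kr^{-2k}$ for the smaller bubble.

At any $r$, the function $g$ and all the $W_i$ except the largest one are $O(dr^{-k})$. Since $f'$ is H\"older continuous of order $2/k\le1$, this gives \eqref{a2}.

\step2 The function $I(a,b)=\min(|a|^{2/k}|b|,|b|^{2/k}|a|)$ is subadditive in each variable. Considering separately $|b|\le|a|/2$ and $|b|>|a|/2$, one checks that
\begin{equation}\label{pt}
|a||f'(a+b)-f'(a)|+|f(a+b)-f(a)-f(b)|\lesssim I(a,b).
\end{equation}
Put $I_{il}=I(W_i,W_l)$. Then $|\cI|\lesssim\sum_{i<l}I_{il}$ and $I_{il}^2\lesssim V_lf(W_i)W_l$. By \eqref{a1}, for $i<l$ we get $\|rI_{il}\|\lesssim q_i^{k/2}$ and $\|I_{il}\|\lesssim q_iz_i$. This proves \eqref{a3}. Together with \eqref{a2}, it also proves the bound for $\|F_0\|$ in \eqref{a4}.

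Next,
\[
r\partial_rF_0=(f'(u)-V)\,rg_r+\sum_j\big[\iota_j(f'(u)-V_j)-f''(W_j)g\big]\,r\partial_rW_j,\qquad|r\partial_rW_j|\lesssim W_j .
\]
The first term is handled by \eqref{a2}. We claim that the $j$th summand is $O(d^{1/k}r^{-2}|g|+\sum_{i\ne j}I_{ij})$. Where $r^kW_j\le d^{1/2}$, this follows from \eqref{pt} and $V_j\lesssim d^{1/k}r^{-2}$. Elsewhere $|g|+\sum_{i\ne j}W_i\lesssim d^{1/2}W_j$, and it follows from Taylor's formula for $f'$ at $W_j$. This proves \eqref{a4}.

\step3 By \eqref{pt},
\[
W_j|f(u)-f(U)-V_jg|\lesssim V_jg^2+|g|\sum_{i\ne j}I_{ij}.
\]
We have $\int V_jg^2\lesssim\lam_j^2G^2$ and, by Cauchy--Schwarz, $\int|g|I_{ij}\lesssim\lam_jGq_{ij}^{k/2}$. So these terms contribute only to the error in \eqref{a5}.

It remains to treat $\cI$. Let $U^+=\sum_{i>j}\iota_iW_i$ and $U^0=\iota_jW_j+U^+$, and write $\cI=\cI_1+\cI_2+\cI_3$ with
\begin{gather*}
\cI_1=f(U)-f(U^0)-\sum_{i<j}\iota_if(W_i),\qquad
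\cI_2=f(U^0)-\iota_jf(W_j)-f(U^+),\\
\cI_3=f(U^+)-\sum_{i>j}\iota_if(W_i).
\end{gather*}
Since $W_j|\cI_1|\lesssim\sum_{i<j\le l}(f(W_i)W_l+f(W_l)W_i)$, we have
\[
\int W_j|\cI_1|\lesssim q_{j-1}^k=\lam_j^2q_{j-1}^2z_{j-1}^2 .
\]
Since $|\cI_3|\lesssim\sum_{j<i<l}V_iW_l$, $W_j\lesssim\lam_j^kr^{-2k}$ and $W_l\le\lam_l^{-k}$, we have
\[
\int W_j|\cI_3|\lesssim\sum_{l\ge j+2}q_{jl}^k=o(q_j^k).
\]
If $j=n$, then $\cI_2=0$. Otherwise rescale so that $\lam_j=1$. Then $q_j^{-k}|\cI_2|\lesssim f'(W)$ by \eqref{pt}, and $q_j^{-k}\cI_2\to\iota_{j+1}f'(W)$ pointwise as $d\to0$. Differentiating $\int f(W_\lam)=\lam^k\int f(W)$ shows that $\int f'(W)\Lambda W=-k\int f(W)=-\kappa\omega^2$. Dominated convergence now gives the main term of \eqref{a5}.
\end{proof}

\end{document}
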